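\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
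\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sI}{\mathsf I}
\newcommand{\sM}{\mathsf M}
\numberwithin{equation}{section}

\title[3D shrinking generalized Ricci solitons and non-uniqueness]{Three-dimensional shrinking generalized Ricci solitons and non-uniqueness of the flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct infinitely many complete, asymptotically conical, $\SO(3)$-invariant shrinking generalized Ricci solitons of gradient type on $\R^3$. Each of them models an isolated finite-time singularity of the generalized Ricci flow on every closed oriented three-manifold, with torsion in any prescribed cohomology class. The number of non-isometric ways of continuing the flow through these singularities is unbounded. Thus three basic features of the three-dimensional Ricci flow are lost in the presence of torsion: curvature pinching, the finite list of simply connected shrinkers, and uniqueness through singularities.
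\end{abstract}
\maketitle

\section{Introduction}
Consider an oriented manifold $M$ with a Riemannian metric $g$ and a closed $3$-form $H$. One calls $(g,H)$ a {\em generalized Ricci soliton} ({\em GRS}) when
\begin{equation}\label{GRS}
\Ric_g=\lambda g-\tfrac12\cL_Xg+\tfrac14\cH_{g,H},\qquad \Delta_gH=2\lambda H-\cL_XH
\end{equation}
for some vector field $X$ and some constant $\lambda$. In these equations $\Delta_g=d\delta_g+\delta_gd$ and $(\cH_{g,H})_{ij}=H_{ikl}H_j{}^{kl}$. The cases $\lambda>0$, $\lambda=0$ and $\lambda<0$ are called {\em shrinking}, {\em steady} and {\em expanding}, and the soliton is of {\em gradient type} when $X=\nabla f$. Solitons generate the self-similar solutions of the {\em generalized Ricci flow} ({\em GRF})
\begin{equation}\label{GRF}
\partial_tg=-2\Ric_g+\tfrac12\cH_{g,H},\qquad \partial_tH=-\Delta_gH.
\end{equation}
This is the one-loop renormalization group flow of the sigma model with a $B$-field \cite{CFMP}, and also the natural Ricci flow for connections with skew-symmetric torsion \cite{Str,GFS}.

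\smallskip

When $H=0$ and $M$ is a closed three-manifold, the singularities of \eqref{GRF} are very rigid. By the Hamilton--Ivey estimate \cite{Ham,Ivey}, their blow-up limits have non-negative sectional curvature. The only complete simply connected gradient shrinkers are $\R^3$, $S^3$ and $S^2\times\R$ \cite{Per,CCZ}. Finally, there is a flow through singularities \cite{KL}, and it is unique \cite{BK}. A basic question about the GRF is how much of this picture survives when $H\neq0$.

Most of the work on three-dimensional solitons concerns the steady case. Streets found a family of examples on $S^3$ \cite{Str2}. Podest\`a and Raffero \cite{PR} constructed positively curved $\SO(3)$-invariant examples on $\R^3$, which are analogues of the Bryant soliton, and Pino Carmona \cite{Pino} found examples with cylindrical symmetry. Cochran and Womack \cite{CW} recently classified the complete $\SO(3)$-invariant steady solitons. They showed that the family of \cite{PR} extends up to a {\em critical} soliton, which is asymptotic to a cone.

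Much less is known about shrinkers. Li and Ye \cite{LY} found one with $H\neq0$ on the round cylinder $S^2\times\R$ and showed that it models a singularity of a homogeneous flow on $S^2\times S^1$. An explicit shrinker on $\R^3$ with a cylindrical end can be read off from the physics literature (see Remark \ref{NATD}). Both have non-negative curvature and look like necks at infinity, so they are compatible with a theory similar to that of the Ricci flow. We show that the general situation is quite different.

\begin{mtheorem}
There is a sequence $(g_k,H_k)$, $k\geq1$, of pairwise non-isometric, complete, asymptotically conical, $\SO(3)$-invariant shrinking generalized Ricci solitons of gradient type on $\R^3$, with $\lambda=\frac12$, having the following properties.
\begin{enumerate}[i)]
\item The form $H_k$ vanishes nowhere, and the Ricci curvature of $g_k$ is negative in some direction at some point.
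\item For every closed oriented three-manifold $M$, every class $c\in H^3(M,\R)$ and every $k$, there is a generalized Ricci flow on $M$ with $[H_t]=c$ that develops an isolated Type I singularity modelled on $(g_k,H_k)$.
\item This flow has at least $k$ pairwise non-isometric continuations through the singularity. Each of them is smooth away from a single point of space-time.
\end{enumerate}
\end{mtheorem}

The notion of continuation is made precise in Definition \ref{DefThrough}. In a suitable gauge, the metrics stay uniformly equivalent to a fixed smooth metric on $M$ before, at and after the singular time. Hence no neck forms along which one could perform surgery, and the singularity is unrelated to the topology of $M$. We make no claim that these singularities are generic.

The closest earlier result is due to Angenent and Knopf \cite{AK}. For the Ricci flow on non-compact manifolds of dimension at least five, they obtained shrinkers whose asymptotic cones can be resolved by arbitrarily many expanders. We follow their idea of exploiting the oscillation of solutions around a cone, which goes back to B\"ohm's work on Einstein metrics \cite{Bohm}. Their cone is Ricci-flat, and three-dimensional Ricci-flat cones are flat. Here its role is played by a cone over a small round two-sphere, which is a soliton only because of the torsion. For the Ricci flow, conical shrinkers were realized as singularities of closed flows by Stolarski \cite{Sto}, and positively curved expanders were glued into closed spaces by Gianniotis and Schulze \cite{GS}. Our gluing argument treats both sides of the singular time and requires neither self-adjointness nor stability.

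\smallskip

The proof has two parts. In the first we consider pairs
\[
g=ds^2+\phi(s)^2d\sigma^2,\qquad H=w(s)\,\vol_g
\]
on $\R^3$, where $d\sigma^2$ is the unit round metric on $S^2$, and we study the scale-invariant quantity $V\coloneqq(\phi',w\phi)$. By a {\em conical soliton} we mean a smooth complete gradient GRS of this form, with radial potential and $w>0$, such that $\phi V'$ is bounded and $V$ has a limit $V_\infty=(p_\infty,y_\infty)\in(0,\infty)^2$ as $s\to\infty$. We identify $V_\infty$ with the asymptotic cone, which is given by $\phi=p_\infty s$ and $w=y_\infty/\phi$. The cone of the critical steady soliton is
\[
V_*=(p_*,y_*)\coloneqq\left(\sqrt{1/3},\sqrt{2/3}\right).
\]

\begin{theorem}\label{ThmSol}
The following hold.
\begin{enumerate}[i)]
\item There is a sequence of conical solitons with $\lambda=\frac12$ whose cones converge to $V_*$ and along which $\sup|\Rm|\to\infty$. After rescaling, they converge to the critical steady soliton. Their Ricci curvatures take negative values.
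\item For every $m$ there is a neighborhood of $V_*$ each point of which is the cone of $m$ conical solitons with $\lambda=-\frac12$ and pairwise distinct values of $\sup|\Rm|$.
\end{enumerate}
\end{theorem}

In Section \ref{SecEq} we show that $V$ satisfies a closed second order system. In Section \ref{SecCone} we describe how the critical steady soliton spirals towards $V_*$. Section \ref{SecInf} deals with solutions close to the cone at infinity. Its main point is a transversality statement, Proposition \ref{PropTrans}, which we derive from a conservation law for the linearized system and from the Phragm\'en--Lindel\"of principle. Theorem \ref{ThmSol} is then obtained in Section \ref{SecMatch} by matching the two regimes.

The second part, carried out in Sections \ref{SecModel} and \ref{SecGlue}, transplants these solitons to closed manifolds.

\begin{theorem}\label{ThmGlue}
Suppose that a conical soliton with $\lambda=\frac12$ and $m\geq1$ conical solitons with $\lambda=-\frac12$ have the same cone. Let $M$ be a closed oriented three-manifold, $o\in M$ and $c\in H^3(M,\R)$. Then there are $m$ generalized Ricci flows on $M$ through an isolated singularity at $(o,0)$ such that
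\begin{enumerate}[i)]
\item they coincide for $t\leq0$, and $[H_t]=c$ for all $t\neq0$;
\item in coordinates centered at $o$, the function $(|x|^2+|t|)(|\Rm|+|H|^2)$ is bounded above and below by positive constants;
\item along the $i$-th flow, $(M,|t|^{-1}g_t,|t|^{-1}H_t,o)$ converges in the smooth pointed sense to the shrinker as $t\to0^-$, and to the $i$-th expander as $t\to0^+$.
\end{enumerate}
\end{theorem}

\noindent{\bf Notation.} We write $e^{12}$ for the volume form of $d\sigma^2$, and $B_a$ for the Euclidean ball of radius $a$ centered at $0\in\R^3$. The letter $C$ denotes positive constants that may change from line to line.

\section{Generalized Ricci flows through singularities}\label{SecDef}
It is convenient to let the flow be modified by a time-dependent vector field $Y$:
\begin{equation}\label{GRFY}
\partial_tg=-2\Ric_g+\tfrac12\cH_{g,H}+\cL_Yg,\qquad \partial_tH=-\Delta_gH+\cL_YH.
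\end{equation}
Pulling back by the flow of $-Y$ turns a solution of \eqref{GRFY} into a solution of \eqref{GRF}.

\begin{definition}\label{DefThrough}
Let $M$ be closed and $o\in M$. A {\em generalized Ricci flow through an isolated singularity at $(o,0)$} is a smooth solution $(g,H,Y)$ of \eqref{GRFY}, with $dH_t=0$, on
\[
\big(M\times(-T,T)\big)\smallsetminus\{(o,0)\},
\]
such that the metrics $g_t$ are uniformly equivalent to a smooth metric on $M$ and $|\Rm|+|H|^2\to\infty$ at $(o,0)$.
\end{definition}

Such a flow gives ordinary solutions of \eqref{GRF} on the closed manifold $M$ for $t<0$ and for $t>0$, and these fit together smoothly away from $o$. With the time vector field $\partial_t-Y$, it is the analogue of a Ricci flow space-time in the sense of \cite{KL}.

We shall work with potentials for $H$. Fix a closed $3$-form $H_M$. Given a $2$-tensor $\cG=g+b$, with positive definite symmetric part $g$ and skew-symmetric part $b$, we put $H=H_M+db$ and
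\[
\mathcal T(\cG,Y)\coloneqq\left(-2\Ric_g+\tfrac12\cH_{g,H}+\cL_Yg\right)+\left(-\delta_gH+\imath_YH\right).
\]
If
\begin{equation}\label{GRFb}
\partial_t\cG=\mathcal T(\cG,Y)+d\omega
\end{equation}
for some time-dependent $1$-form $\omega$, then $(g,H,Y)$ solves \eqref{GRFY}. On $\R^3$ we always take $H_M=0$.

\section{Rotationally invariant solitons: the equations}\label{SecEq}
Let
\[
g=ds^2+\phi^2d\sigma^2,\qquad b=B\,e^{12},\qquad H=db=w\,\vol_g,\qquad X=f'\partial_s,
\]
where $\phi,B,w,f$ are functions of $s$. The second equation in \eqref{GRS} is the exterior derivative of
\begin{equation}\label{beq}
\delta_gH+\imath_XH=2\lambda b.
\end{equation}
By the formulas in \cite[Sect.~3]{PR}, the first equation in \eqref{GRS} and \eqref{beq} amount to
\begin{equation}\label{ODE}
\left\{\begin{aligned}
\phi\phi''&=1-\phi'^2+\phi\phi'f'-\left(\lambda+\tfrac12w^2\right)\phi^2,\\
f''&=2\phi''/\phi+\lambda+\tfrac12w^2,\\
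w'&=f'w-2\lambda B/\phi^2,\qquad B'=w\phi^2.
\end{aligned}\right.
\end{equation}
Extending the variables used in \cite[Sect.~6]{PR}, we set
\[
p=\phi',\qquad n=2\phi'-\phi f',\qquad y=w\phi,\qquad \beta=2B/\phi^2,\qquad L=\lambda\phi^2,
\]
so that $V=(p,y)$. These quantities do not change under the rescaling $(g,b,X,\lambda)\mapsto(\alpha^2g,\alpha^2b,\alpha^{-2}X,\alpha^{-2}\lambda)$. Denoting $\phi\frac{d}{ds}$ by a dot, we can write \eqref{ODE} as
\begin{equation}\label{Sys}
\left\{\begin{aligned}
\dot p&=1+p^2-pn-\tfrac12y^2-L, &\qquad \dot\beta&=2y-2p\beta,\\
\dot n&=p(n-2p)-\tfrac12y^2-L, & \dot L&=2pL,\\
\dot y&=(3p-n)y-L\beta.
\end{aligned}\right.
\end{equation}
A direct computation shows that
\begin{equation}\label{Cons}
\cC\coloneqq\phi^{-2}\left(2+2p^2+\tfrac12y^2-n^2\right)\qquad\text{satisfies}\qquad\dot\cC=\lambda(2n-4p-\beta y).
\end{equation}
For $\lambda=0$ this is the conservation law of \cite{PR}, and the constant $\cC$ is the one denoted there by $6q+5$.

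Wherever $p>0$ we use $r=\phi$ as the independent variable. We put $D\coloneqq r\frac d{dr}$, so that the dot equals $pD$ and $L=\lambda r^2$.

\begin{lemma}\label{LemV}
In the region where $p>0$ and $L\neq0$, the system \eqref{Sys} is equivalent to
\begin{equation}\label{EqV}
p^2D^2V=L\,DV+\cN(V,DV),
\end{equation}
where
\[
\cN(V,DV)=\left(2p^2+\tfrac12y^2-1\right)DV+py\,(-Dy,\,4Dp)-(1-|V|^2)V.
\]
\end{lemma}
\begin{proof}
We differentiate the equations for $\dot p$ and $\dot y$ and use $\dot n=1-|V|^2-2L-\dot p$. This gives
\[
\ddot V=(3p-n)\dot V+y\,(-\dot y,4\dot p)-(1-|V|^2)V.
\]
Now $\ddot V=p^2D^2V+\dot p\,DV$ and $(3p-n)p-\dot p=2p^2+\frac12y^2-1+L$, whence \eqref{EqV}. Conversely, for fixed $L\neq0$ the map $(p,y,n,\beta)\mapsto(V,DV)$ defined by \eqref{Sys} is a diffeomorphism of $\{p>0\}$.
\end{proof}

Next we solve the equations near the origin.

\begin{proposition}\label{PropLoc}
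For any values of $\lambda$, $w(0)$ and $\cC(0)$, there is a solution of \eqref{ODE} for which $g$, $b$ and $X$ are smooth on a ball around $0\in\R^3$. It depends smoothly on these three parameters, and the construction is compatible with rescaling.
\end{proposition}
\begin{proof}
Write $p=1+r^2P$, $f'=rF$, $B=r^3Q$, and let $S=4P-F+\lambda+\frac12w^2$. Modulo $r^2$ times functions of $(P,F,w,Q,r^2,\lambda)$ that are analytic near $r=0$, the system \eqref{ODE} reads
\[
DP=-S,\qquad DF=-S,\qquad Dw=0,\qquad DQ=w-3Q.
\]
Hence $\mathbf u=(F-P,\,w,\,S,\,3Q-w)$ has to satisfy $D\mathbf u=-\mathsf J\mathbf u+r^2\mathbf h(\mathbf u,r^2,\lambda)$, with $\mathsf J=\mathrm{diag}(0,0,3,3)$ and $\mathbf h$ analytic. Given $\mathbf u_0\in\ker\mathsf J$, we look for $\mathbf u$ as a function of $r^2$ solving
\[
\mathbf u(r^2)=\mathbf u_0+r^2\int_0^1\tau^{1+\mathsf J}\,\mathbf h\big(\mathbf u(\tau^2r^2),\tau^2r^2,\lambda\big)\,d\tau.
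\]
The right-hand side is a contraction on holomorphic functions of $r^2$ in a small disc that are uniformly close to $\mathbf u_0$. So there is a unique solution, and it is analytic in $(r^2,\mathbf u_0,\lambda)$. With $r=|x|$, the tensors $g=p^{-2}dr^2+r^2d\sigma^2$, $b=Qr^3e^{12}$ and $X=pF\,r\partial_r$ are smooth at $x=0$. Finally $\cC(0)=4(F-P)(0)+\frac12w(0)^2$, so prescribing $\mathbf u_0$ is the same as prescribing $w(0)$ and $\cC(0)$.
\end{proof}

\begin{remark}\label{NATD}
For $\lambda=\frac12$, the system \eqref{ODE} has the explicit solution
\[
\phi=\frac s{\sqrt{1+s^2}},\qquad B=\frac{s^3}{1+s^2},\qquad f=\frac{s^2}2-\log(1+s^2).
\]
This is the non-abelian dual of the round three-sphere \cite{FJ}. Its end is cylindrical, and it plays no role below.
\end{remark}

\section{The cone and the critical steady soliton}\label{SecCone}
For every $\lambda$, the system \eqref{ODE} has the singular solution
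\[
\phi=\frac s{\sqrt3},\qquad w=\frac{\sqrt2}s,\qquad B=\frac{\sqrt2}6s^2,\qquad f'=\lambda s-\frac1s.
\]
Along it $V=V_*$, $\beta=\sqrt2$, $n=\sqrt3(1-L)$ and $\cC=\lambda(6-3L)$. To describe nearby solutions with $\lambda\neq0$, we introduce
\[
\gamma\coloneqq\cC/\lambda+3L-6,\qquad Z\coloneqq(p-p_*,\ y-y_*,\ \beta-\sqrt2,\ \gamma).
\]
Where $n>0$, equation \eqref{Cons} gives
\begin{equation}\label{gamma}
n=\sqrt{2+2p^2+\tfrac12y^2-L(\gamma+6-3L)},\qquad \dot\gamma=2n-4p-\beta y+6pL.
\end{equation}
Therefore \eqref{Sys} takes the form
\begin{equation}\label{EqZ}
DZ=\cF(Z,\lambda r^2),
\end{equation}
where $\cF$ is analytic near $\{0\}\times[-\frac12,\frac12]$ and $\cF(0,L)=0$. Notice that $\cF(Z,0)$ does not depend on $\gamma$. Put $\sM(L)\coloneqq\partial_Z\cF(0,L)$. Then
\begin{equation}\label{M0}
\sM(0)=\begin{pmatrix}-5/3&-7\sqrt2/6&0&0\\ 7\sqrt2/3&-1/3&0&0\\ *&*&-2&0\\ *&*&*&0\end{pmatrix}.
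\end{equation}
The eigenvalues of this matrix are $\mu,\bar\mu,-2,0$, where
\[
\mu\coloneqq-1+i\sqrt5,
\]
and its kernel is spanned by $e_4=(0,0,0,1)$.

The {\em critical steady soliton} is the solution given by Proposition \ref{PropLoc} for $\lambda=0$, $w(0)=1$ and $\cC(0)=0$. Cochran and Womack \cite{CW} proved that it converges to the cone, and they observed that the cone is a focus of the relevant planar system. We include a short proof by a different method, in the form needed later.

\begin{proposition}\label{PropSteady}
The critical steady soliton is complete and has $w>0$. Along it, the equation $\dot\gamma=2n-4p-\beta y$ has a solution $\gamma^0$ tending to zero at infinity. The resulting function $Z^0(r)$ is defined for large $r$, solves $DZ^0=\cF(Z^0,0)$, and satisfies
\begin{equation}\label{spiral}
Z^0(r)=\re(r^\mu e_\mu)+O(r^{-3/2}),
\end{equation}
where $e_\mu\neq0$ and $\sM(0)e_\mu=\mu e_\mu$. Moreover, the radial Ricci curvature takes both signs.
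\end{proposition}
\begin{proof}
From $w'=f'w$ we get $w>0$, so $y>0$ for $s>0$. Since $\cC\equiv0$ and $n(0)=2$, we have $n=(2+2p^2+\frac12y^2)^{1/2}>|p|$. Let $\eta\coloneqq3p-n=\dot y/y$. Then \eqref{Sys} gives $\dot\eta=-(n-p)\eta+1-\frac32y^2$, and so
\[
\left(\tfrac12\eta^2+\tfrac34y^2-\log y\right)^{\displaystyle\cdot}=-(n-p)\eta^2\leq0.
\]
Thus $\eta$ and $\log y$ are bounded in the forward direction. The same is true of $p$ and $n$, because $7p^2-6p\eta+\eta^2=2+\frac12y^2$. Hence the solution of \eqref{Sys} exists for all forward times. By LaSalle's invariance principle, the limit set of $(p,n,y)$ is contained in $\{\eta=0,\ y^2=\frac23\}$, and there $3p=n>0$ and $7p^2=\frac73$. It follows that $V\to V_*$, that $\phi$ and $s$ tend to infinity, and that $\beta\to\sqrt2$.

The function $V-V_*$ is a non-zero solution of an autonomous planar system whose linear part has eigenvalues $\mu,\bar\mu$. In a suitable Euclidean norm we therefore have $D\log|V-V_*|=-1+O(|V-V_*|)$, so $|V-V_*|$ is comparable to $r^{-1}$. The equations for $\beta$ and $\gamma$ then give $\beta-\sqrt2=O(r^{-1})$ and $D\gamma=O(r^{-1})$. So $\gamma^0$ exists and $Z^0=O(r^{-1})$. Now $DZ^0=\sM(0)Z^0+O(r^{-2})$, and variation of constants yields \eqref{spiral}. The lower bound for $|V-V_*|$ shows that $e_\mu\neq0$.

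By \eqref{M0}, the first component of $e_\mu$ is not zero. Hence $Dp$ changes sign, and so does $\Ric(\partial_s,\partial_s)=-2pDp/r^2$.
\end{proof}

\section{The equation near infinity}\label{SecInf}
From now on $\lambda=\pm\frac12$, and we put $z\coloneqq3L=3\lambda r^2$, so that $D=2z\frac d{dz}$. The linearization of \eqref{EqV} at $V_*$ is
\begin{equation}\label{Lin}
\sI(D)u\coloneqq D^2u+\sA Du+\sB u=z\,Du,
\end{equation}
where
\[
\sA=\begin{pmatrix}0&\sqrt2\\-4\sqrt2&0\end{pmatrix},\qquad \sB=-\begin{pmatrix}2&2\sqrt2\\2\sqrt2&4\end{pmatrix}.
\]
One finds $\det\sI(\nu)=\nu(\nu-2)(\nu^2+2\nu+6)$. The constant $u_c\coloneqq(\sqrt2,-1)$ solves \eqref{Lin}. We identify solutions of \eqref{EqV} and \eqref{Lin} with their Cauchy data at $r=1$.

\begin{lemma}\label{LemOut}
There are a neighborhood $\mathcal O$ of $(V_*,0)$ in $\R^4$ and a smooth map $\Psi\colon\mathcal O\to\R^2$, vanishing at $(V_*,0)$, with the following properties. Here $d\Psi$ denotes the differential at $(V_*,0)$.
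\begin{enumerate}[i)]
\item Let $\lambda=\frac12$. Every solution with data in $\Psi^{-1}(0)$ exists on $[1,\infty)$ and satisfies
\begin{equation}\label{small}
|V-V_*|+r|DV|\leq\tfrac14.
\end{equation}
The map $d\Psi$ is onto, its kernel contains $u_c$, and all solutions in its kernel are bounded on $[1,\infty)$.
\item Let $\lambda=-\frac12$. Every solution with data in $\mathcal O$ exists on $[1,\infty)$ and satisfies \eqref{small}. Moreover $\Psi=V(\infty)-V_*$. Every solution $u$ of \eqref{Lin} has $Du=O(r^{-1})$ and $d\Psi(u)=u(\infty)$. If $u(\infty)=0$, then $|u|\leq Cr^Ce^{z/2}$ for $r\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u=V-V_*$ and $U=DV$, equation \eqref{EqV} becomes
\[
(D-z)U=\mathcal R(u,U)\coloneqq(p^{-2}-3)LU+p^{-2}\cN(V,U).
\]
For $R\geq1$, let $\mathcal Y_R$ be the Banach space of continuous pairs $(u,U)$ on $[R,\infty)$ with finite norm $\sup|u|+\sup r|U|$. Then $\mathcal R$ is a smooth map from a ball in $\mathcal Y_R$ to the space of continuous functions $h$ with finite norm $\sup|h|/r$. Its differential at $0$ is $-\sA U-\sB u$, which has norm at most $C/R$. Define
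\[
\mathcal Sh(r)=\int_{r_0}^re^{(z(r)-z(\varrho))/2}\,h(\varrho)\,\frac{d\varrho}\varrho,
\]
with $r_0=\infty$ if $\lambda>0$ and $r_0=R$ if $\lambda<0$. Then $(D-z)\mathcal Sh=h$ and $r|\mathcal Sh|\leq C\sup|h|/r$, with $C$ independent of $R$. An element of $\mathcal Y_R$ close to $0$ solves the equation if and only if
\begin{equation}\label{Int}
u(r)=u_R+\int_R^rU\,\frac{d\varrho}\varrho,\qquad U=\mathcal S\mathcal R(u,U)+e^{(z(r)-z(R))/2}U_R
\end{equation}
for some $u_R,U_R\in\R^2$, where $U_R=0$ if $\lambda>0$. The same holds for the linearized equation. For all large $R$, the differential at $0$ of the right-hand sides with respect to $(u,U)$ has norm at most $\frac12$. We fix such an $R$. By the implicit function theorem, \eqref{Int} has a small solution that depends smoothly on the small parameters $u_R,U_R$. Data at $r=1$ and at $r=R$ are related by a local diffeomorphism, so it suffices to define $\Psi$ in terms of the latter.

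If $\lambda>0$, the solutions just found have $U(R)=\psi(u(R))$ for a smooth map $\psi$, and we set $\Psi=U(R)-\psi(u(R))$. The kernel of $d\Psi$ consists of the solutions of \eqref{Lin} that belong to $\mathcal Y_R$. This proves i).

If $\lambda<0$, then $(u_R,U_R)$ are the Cauchy data at $R$, and we set $\Psi=u_R+\int_R^\infty U\,d\varrho/\varrho$. Only the last assertion in ii) remains to be proved. For a solution of \eqref{Lin} and every large $R$, the linearization of \eqref{Int} gives $\|(u,Du)\|_{\mathcal Y_R}\leq2|u(R)|+2R|Du(R)|$. Hence
\[
|u(\infty)-u(R)|\leq\tfrac2R|u(R)|+2|Du(R)|.
\]
If $u(\infty)=0$, it follows that $|u|\leq4|Du|$ for large $r$. Then \eqref{Lin} gives $D|Du|^2\leq2(z+C)|Du|^2$, and the claim follows by integration.
\end{proof}

None of the numbers $\mu+2j$ and $2j$, with $j\geq1$ an integer, is an eigenvalue of $\sM(0)$. By the Frobenius method, the linearization $DZ=\sM(\lambda r^2)Z$ of \eqref{EqZ} has solutions
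\[
Z_\mu=r^\mu\big(e_\mu+O(r^2)\big),\qquad Z_0=e_4+O(r^2)
\]
on $(0,1]$, where the remainders are convergent power series in $r^2$ near $0$. Let $u_\mu$ and $u_0$ consist of their first two components. For $L\neq0$ the map $Z\mapsto(V,DV)$ is a local diffeomorphism at $Z=0$. Therefore $u_\mu$ and $u_0$ are non-zero solutions of \eqref{Lin}. Since $z=0$ is the only finite singular point of \eqref{Lin}, we have
\[
u_\mu=r^\mu h_\mu(z),\qquad u_0=h_0(z),
\]
with $h_\mu$ and $h_0$ entire, $h_\mu(0)\neq0$ and $h_0(0)=0$. The only positive root of $\det\sI$ is $2$, and $\ker\sI(2)$ is spanned by $(0,1)$. Thus
\begin{equation}\label{u0}
u_0=\kappa z\,(0,1)+O(z^2),\qquad\kappa\neq0.
\end{equation}

\begin{proposition}\label{PropTrans}
For both signs of $\lambda$, the vectors $\xi_0\coloneqq d\Psi(u_0)\in\R^2$ and $\xi_\mu\coloneqq d\Psi(u_\mu)\in\C^2$ are linearly independent over $\C$.
\end{proposition}
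\begin{proof}
Equation \eqref{Lin} can be written as $\frac d{dz}(u,Du)=(0,\frac12Du)+z^{-1}\mathsf K(u,Du)$, with $\mathsf K$ a constant matrix. Integrating along rays in the complex plane, we obtain
\begin{equation}\label{growth}
|h_0(z)|+|h_\mu(z)|\leq C(1+|z|)^Ce^{\max\{0,\re z\}/2}.
\end{equation}
We shall use the following fact: an entire function of exponential type that grows at most polynomially on the real and imaginary axes is a polynomial. It follows from the Phragm\'en--Lindel\"of principle in the four quadrants and from Liouville's theorem.

Let $\lambda=\frac12$. If $\xi_0=0$, then $h_0$ is bounded on the positive real axis, so it is a polynomial by \eqref{growth}. Its degree $j$ is positive by \eqref{u0}. But then the right-hand side of \eqref{Lin} has degree $j+1$, while the left-hand side has degree at most $j$. Hence $\xi_0\neq0$. The solutions $u_c,u_0,u_\mu,\bar u_\mu$ have distinct leading exponents at $r=0$, so they form a basis. As $d\Psi$ is onto and annihilates $u_c$, the vectors $\xi_0,\xi_\mu,\bar\xi_\mu$ span $\C^2$. Therefore $\xi_\mu$ is not a multiple of the real vector $\xi_0$.

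Let $\lambda=-\frac12$. Consider the covector $\theta(u)=5\sqrt2\,u^1+u^2$, where $u=(u^1,u^2)$. We have
\[
\theta\circ\sI(\nu)=(\nu-2)\left(\sqrt2(5\nu+6),\ \nu+12\right).
\]
Since $D(z^{-1}h)=z^{-1}(D-2)h$, the quantity
\[
J(u)\coloneqq z^{-1}\left(\sqrt2(5D+6)u^1+(D+12)u^2\right)-\theta(u)
\]
is constant along solutions of \eqref{Lin}. Letting $r\to\infty$, we see that $J(u)=-\theta(d\Psi(u))$. Letting $r\to0$ and using \eqref{u0}, we get $J(u_0)=14\kappa$. The constant $J(u_\mu)$ equals $r^{\mu-2}$ times a power series in $r^2$, so it is zero. Thus $\theta(\xi_0)\neq0=\theta(\xi_\mu)$, and it remains to show that $\xi_\mu\neq0$.

Suppose $\xi_\mu=0$. The entire function $e^{-z/2}h_\mu$ grows at most polynomially on the negative real axis by Lemma \ref{LemOut}, and on $\{\re z\geq0\}$ by \eqref{growth}. So it is a non-zero polynomial, say of degree $j$. The function $\tilde u=e^{-z/2}u_\mu$ solves
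\[
\sI(D)\tilde u+z(D+2+\sA)\tilde u=0.
\]
The term of highest order shows that $-(\mu+2j+2)$ is an eigenvalue of $\sA$. This is impossible, because the eigenvalues of $\sA$ are $\pm2\sqrt2\,i$.
\end{proof}

\section{Existence of complete shrinking and expanding solitons}\label{SecMatch}
Let $\gamma_o$ be the value of $\gamma^0$ at the origin of the critical steady soliton. For $\eps>0$ and $a\in\R$, we consider the solution given by Proposition \ref{PropLoc} with
\begin{equation}\label{data}
\lambda=\pm\tfrac12,\qquad w(0)=\eps^{-1},\qquad\cC(0)=\lambda(6+\gamma_o+\eps a).
\end{equation}
The last condition says that $\gamma=\gamma_o+\eps a$ at the origin.

\begin{proposition}\label{PropIn}
Fix $a_0>0$. For $|a|\leq a_0$ and $\eps$ small, the solution \eqref{data} extends, with $w>0$, up to $r=1$. Its value there depends continuously on $(\eps,a)$, and
\begin{equation}\label{Z1}
Z(1)=\eps\left(\re\big(\eps^{-i\sqrt5}Z_\mu(1)\big)+aZ_0(1)\right)+O(\eps^{3/2})
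\end{equation}
uniformly in $a$. The maximum of $|\Rm|$ on this region is comparable to $\eps^{-2}$. As $\eps\to0$, the pair $(\eps^{-2}g,\eps^{-2}H)$ converges smoothly on compact sets to the critical steady soliton.
\end{proposition}
\begin{proof}
The rescaled pair $(\eps^{-2}g,\eps^{-2}H)$ has $w(0)=1$, while its parameters $\lambda$ and $\cC(0)$ are $O(\eps^2)$. Hence on each compact set it differs from the critical steady soliton by $O(\eps^2)$. The same is true of the scale-invariant quantity
\[
\gamma-\gamma|_{s=0}=\int_0^s(-2f'-\beta w+6\lambda p\phi)\,ds.
\]
Fix $R$ so large that $Z^0$ stays in a small ball within the domain of $\cF$ for $r\geq R$. On $[R\eps,1]$ we put
\[
\tilde Z(r)\coloneqq Z^0(r/\eps)+\eps a\,e_4,\qquad E\coloneqq Z-\tilde Z.
\]
We have just shown that $E(R\eps)=O(\eps^2)$. Moreover $|\tilde Z|\leq C\eps/r$, and $D\tilde Z=\cF(\tilde Z,0)$ because $\cF(\cdot,0)$ does not depend on $\gamma$. As $\cF(0,L)=0$, Taylor's formula gives
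\begin{equation}\label{EqE}
DE=\sM(L)E+\big(\sM(L)-\sM(0)\big)\tilde Z+O\left(\big(\tfrac\eps r+|E|\big)|E|+\eps^2\right)
\end{equation}
as long as $E$ is small.

The matrix $\sM(0)$ is diagonalizable, its eigenvalues have non-positive real part, and $\sM(L)-\sM(0)=O(r^2)$. So the propagator of $D-\sM(\lambda r^2)$ from $r_1$ to $r_2$ is bounded uniformly for $0<r_1\leq r_2\leq1$. As long as $|E|\leq\sqrt\eps$, we obtain
\[
|E(r)|\leq C\eps r+C\int_{R\eps}^r\left(\frac\eps\varrho+\sqrt\eps\right)|E(\varrho)|\,\frac{d\varrho}\varrho.
\]
Gronwall's inequality gives $|E|\leq C\eps r$. For small $\eps$, the solution therefore exists and satisfies this bound on all of $[R\eps,1]$. In particular $p,y>0$ there, and the error term in \eqref{EqE} is $O(\eps^2)$.

Now let
\[
\hat Z\coloneqq\re\big((r/\eps)^\mu e_\mu\big)+\eps a\,e_4,\qquad \hat E\coloneqq\re(\eps^{-\mu}Z_\mu)+\eps aZ_0-\hat Z.
\]
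Then $\hat E=O(\eps r)$ and $D\hat E=\sM(L)\hat E+(\sM(L)-\sM(0))\hat Z$. By \eqref{spiral} we have $|\tilde Z-\hat Z|\leq C(\eps/r)^{3/2}$. Consequently
\[
\big(D-\sM(L)\big)(E-\hat E)=O(\eps^{3/2}r^{1/2}),\qquad (E-\hat E)(R\eps)=O(\eps^2).
\]
Hence $E-\hat E=O(\eps^{3/2})$, and $Z(1)=\hat Z(1)+\hat E(1)+O(\eps^{3/2})$. This is \eqref{Z1}.

For $r\geq R\eps$, the radial and tangential sectional curvatures $-pDp/r^2$ and $(1-p^2)/r^2$ are $O(\eps^{-2})$. On the remaining ball, $\eps^{-2}g$ converges to a non-flat metric. This proves the assertion on $|\Rm|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSol}]
Fix $\lambda=\pm\frac12$. By Proposition \ref{PropTrans}, there are linear coordinates on $\R^2$ in which $\xi_0=(1,0)$ and $\xi_\mu=(\xi',\xi'')$ with $\xi''\neq0$. Put $a_0=|\xi'|+1$. For small $\eps$ and $|a|\leq a_0$, let $\Theta(\eps,a)$ be the value of $\Psi$ on the Cauchy data at $r=1$ of the solution \eqref{data}. The map $\Theta$ is continuous, and \eqref{Z1} gives
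\[
\eps^{-1}\Theta(\eps,a)=\left(a+\re(\eps^{-i\sqrt5}\xi'),\ \re(\eps^{-i\sqrt5}\xi'')\right)+O(\eps^{1/2}).
\]
Choose $\eps_0$ so that $\eps_0^{-i\sqrt5}\xi''$ is real, and let
\[
\eps_j=e^{-j\pi/\sqrt5}\eps_0,\qquad\mathcal D_j=[\eps_{j+1},\eps_j]\times[-a_0,a_0].
\]
For large $j$, the first component of $\Theta$ has strictly opposite signs on the sides $a=\pm a_0$ of $\mathcal D_j$. The second component has strictly opposite signs on the other two sides. These conditions persist if a small constant vector is subtracted from $\Theta$. By the Poincar\'e--Miranda theorem, a continuous map satisfying them has a zero in the rectangle. Thus $\Theta(\mathcal D_j)$ contains a neighborhood of $0$.

By Lemmas \ref{LemV} and \ref{LemOut}, the solution \eqref{data} extends to all $r\geq1$ and satisfies \eqref{small} if $\lambda=-\frac12$, or if $\lambda=\frac12$ and $\Theta(\eps,a)=0$. In these cases $p$ and $y$ stay between positive constants and converge, so the solution is a conical soliton. By Proposition \ref{PropIn} and \eqref{small}, it satisfies
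\begin{equation}\label{supRm}
C^{-1}\eps^{-2}\leq\sup|\Rm|\leq C\eps^{-2}.
\end{equation}

For $\lambda=\frac12$, we pick a zero of $\Theta$ in each $\mathcal D_j$. The data at $r=1$ converge to $(V_*,0)$, so the corresponding solutions of \eqref{Int} converge to zero, and the cones converge to $V_*$. The other assertions in i) follow, for large $j$, from \eqref{supRm} and Propositions \ref{PropIn} and \ref{PropSteady}.

For $\lambda=-\frac12$, the cone of the solution is $V_*+\Theta(\eps,a)$. We choose large indices $j_1<\dots<j_m$ so far apart that the ranges of $\sup|\Rm|$ allowed by \eqref{supRm} on the rectangles $\mathcal D_{j_i}$ are disjoint. Then $V_*+\bigcap_i\Theta(\mathcal D_{j_i})$ is the neighborhood required in ii).
\end{proof}

\section{Self-similar flows through a cone}\label{SecModel}
We now join a shrinker to an expander across $t=0$. A function on $(\R^3\times\R)\smallsetminus\{0\}$ is called {\em homogeneous of degree $j$} if it is multiplied by $a^j$ under $(x,t)\mapsto(ax,a^2t)$, $a>0$. We put $\bar\rho\coloneqq(|x|^2+|t|)^{1/2}$.

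\begin{proposition}\label{PropModel}
Suppose that two conical solitons, with $\lambda=\frac12$ and $\lambda=-\frac12$, have the same cone. Then there is a smooth solution $(\bar\cG,\bar Y)$ of $\partial_t\bar\cG=\mathcal T(\bar\cG,\bar Y)$ on $(\R^3\times\R)\smallsetminus\{0\}$ that is isometric to the shrinker at $t=-1$ and to the expander at $t=1$. The Cartesian components of $\bar\cG=\bar g+\bar b$ and of $\bar Y$ are homogeneous of degree $0$ and $-1$, respectively. For $t\leq0$, the solution depends only on the shrinker.
\end{proposition}
\begin{proof}
For each soliton we take $B=\int_0^sw\phi^2\,ds$. Integrating the second equation in \eqref{GRS} from the origin shows that \eqref{ODE} holds. After an equivariant change of coordinates we may assume that $\phi=|x|$ for large $|x|$. For $\lambda t<0$, we let $\psi_t(x)=x/\sqrt{|t|}$ and define
\[
\bar\cG_t=|t|\,\psi_t^*(g+b),\qquad\bar Y_t=|t|^{-1}\psi_t^*\big(\lambda x^i\partial_i-X\big).
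\]
At $|t|=1$ we have $\partial_t\bar\cG=-2\lambda(g+b)+\lambda\cL_{x^i\partial_i}(g+b)$. Moreover $\cL_{x^i\partial_i}b=\imath_{x^i\partial_i}H$, because $b$ has no radial component. So \eqref{GRS} and \eqref{beq} give $\partial_t\bar\cG=\mathcal T(\bar\cG,\bar Y)$ at $|t|=1$, and by homogeneity at all $t\neq0$.

It remains to prove smoothness across $t=0$ for $x\neq0$. Let $r=|x|$ and $\zeta=t/r^2$. On the soliton, at the point $\psi_t(x)$, we have $\zeta=-1/(2L)$ when $|\zeta|$ is small. Regarding $p,y,\beta$ as functions of $\zeta$, we find from \eqref{Sys} that
\[
\bar g=\frac{dr^2}{p^2}+r^2d\sigma^2,\qquad\bar b=\tfrac12\beta r^2e^{12},\qquad\bar Y=\frac1r\left(1-p^2-\tfrac12y^2-pDp\right)\partial_r.
\]
Solving the equations for $\dot p$ and $\dot y$ for $n$ and $\beta$ shows that $\beta$ is a polynomial in $\zeta,p^{-1},V,DV$. Since $D=-2\zeta\partial_\zeta$, it is enough to prove that $V$ is a smooth function of $\zeta$ across $\zeta=0$.

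We first claim that all the functions $U_j\coloneqq D^jV$ are bounded at infinity on each soliton. This holds for $j\leq1$ by definition. Let $j\geq2$ and suppose that $U_0,\dots,U_{j-1}$ are bounded. Applying $(D-2)^{j-1}$ to \eqref{EqV}, we obtain $p^2DU_j=LU_j+O(1+|U_j|)$. Thus
\[
D\log|U_j|=p^{-2}L+O(1)\qquad\text{wherever }|U_j|\geq1.
\]
If $\lambda<0$, this shows that $U_j$ is bounded. If $\lambda>0$ and $|U_j|\geq1$ at a sufficiently distant point, then $U_j$ grows exponentially in $L$ from there on. This cannot happen, since \eqref{EqV} expresses $U_j$ as a polynomial in $L,p^{-1},V,DV$. The claim follows.

As $LD=\partial_\zeta$, equation \eqref{EqV} reads
\[
\partial_\zeta V=p^2D^2V-\cN(V,DV)
\]
for both signs of $\lambda$. Using $\partial_\zeta D=(D-2)\partial_\zeta$, we see inductively that each $\partial_\zeta^jV$ is a universal polynomial in $V,DV,D^2V,\dots$, and so it is bounded. Hence $V$ is smooth up to $\zeta=0$ from either side. At $\zeta=0$ we have $D^jV=0$ for $j\geq1$, so both Taylor series are determined in the same way by $V_\infty$. They therefore agree.
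\end{proof}

By homogeneity and compactness of $\{\bar\rho=1\}$, the metric $\bar g$ is uniformly equivalent to the Euclidean one. Since $w>0$ and $y_\infty>0$, the norm of $\bar H=d\bar b$ is comparable to $\bar\rho^{-1}$.

\section{Flows on closed three-manifolds}\label{SecGlue}
In this section we prove Theorem \ref{ThmGlue}. Proposition \ref{PropModel} provides $m$ model flows, which agree for $t\leq0$. We denote any one of them by $(\bar\cG,\bar Y)$, and we choose all constants so that they work for every model. Everything constructed for $t\leq0$ will be independent of the expander.

We use the standard theory of linear parabolic systems with scalar principal part \cite{Fri,LSU}. Specifically, we need unique solvability of the Cauchy problem and the scalar maximum principle, both in the class of functions of polynomial growth. We also need the local Schauder estimates, in the interior and up to the initial time, whose constants remain bounded as the time interval shrinks.

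\subsection{The perturbation problem}
Identify a neighborhood of $o$ with $B_{20}$ by an oriented chart. Let $\chi_a(x)=\chi(x/a)$, where $0\leq\chi\leq1$ is smooth, equal to $1$ on $B_1$ and supported in $B_2$. Choose a metric $g_M$ on $M$ and a form $H_M\in c$ vanishing on $B_{16}$. Put
\[
\tilde\cG=\chi_8\bar\cG+(1-\chi_8)g_M,\qquad\hat Y=\chi_8\bar Y,\qquad\tilde\cE=\mathcal T(\tilde\cG,\hat Y)-\partial_t\tilde\cG.
\]
The tensor $\tilde\cE$ vanishes on $B_8$, so it is smooth on $M\times\R$. Our approximate solution is
\[
\hat\cG=\hat g+\hat b\coloneqq\tilde\cG+t\,\tilde\cE|_{t=0},\qquad|t|\leq T_0,
\]
where $T_0$ is so small that $\hat g$ is uniformly positive definite. Its error $\cE\coloneqq\mathcal T(\hat\cG,\hat Y)-\partial_t\hat\cG$ is smooth, and it vanishes on $B_8$ and at $t=0$.

We look for a solution of \eqref{GRFb} of the form $\cG=\hat\cG+v$, in DeTurck's gauge
\[
Y^l=\hat Y^l+g^{ij}\big(\Gamma_{ij}^l-\hat\Gamma_{ij}^l\big),\qquad\omega_l=g^{ij}\hat\nabla_i\vartheta_{jl},
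\]
where $\vartheta$ is the skew-symmetric part of $v$. As usual, the second order part of $-2\Ric_g+\cL_Yg$ is $g^{ij}\hat\nabla_i\hat\nabla_jg$. The second order part of $(-\delta_gH)_{kl}$ is
\[
g^{ij}\hat\nabla_i\big(\hat\nabla_j\vartheta_{kl}+\hat\nabla_k\vartheta_{lj}+\hat\nabla_l\vartheta_{jk}\big),
\]
and $d\omega$ cancels the last two terms up to lower order. Thus \eqref{GRFb} becomes $\partial_tv=g^{ij}\hat\nabla_i\hat\nabla_jv+\Phi(x,t,v,\hat\nabla v)$, with $\Phi$ smooth away from $(o,0)$ and $\Phi(x,t,0,0)=\cE$. We write this equation as
\begin{equation}\label{PDE}
\cP v=\cE+\cQ(v),
\end{equation}
where $\cP$ is linear and $\cQ$ vanishes to second order in $(v,\hat\nabla v,\hat\nabla^2v)$. On $B_8$, equation \eqref{PDE} coincides with the corresponding equation for perturbations of the model on $\R^3$, which is invariant under $v(x,t)\mapsto v(ax,a^2t)$. In particular, $\cP$ agrees on $B_8$ with an operator
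\[
\bar\cP v=\partial_tv-\bar g^{ij}\partial_i\partial_jv-\mathsf b^i\partial_iv-\mathsf cv,
\]
whose matrix coefficients $\mathsf b^i$ and $\mathsf c$ are smooth and homogeneous of degree $-1$ and $-2$.

Let $\rho=\min\{1,\bar\rho\}$ in the chart and $\rho=1$ elsewhere, and fix $\alpha\in(0,1)$. For $j\in\{0,2\}$ and a tensor $v$ on $M\times I$, with the point $(o,0)$ always removed, we define
\[
\|v\|_{j,N}\coloneqq\sup_{(x,t)}\ \rho(x,t)^{-N}\,|v|_{j,\alpha;(x,t)}.
\]
Here $|v|_{j,\alpha;(x,t)}$ is the parabolic $C^{j,\alpha}$ norm of the components of $v$ on the part of $M\times I$ within parabolic distance $\rho(x,t)/10$ of $(x,t)$, computed after rescaling this distance to $1$. On $\R^3\times I$ we use the same definition with $\bar\rho$ in place of $\rho$. Let $N\geq0$, and let $I$ be $[-T,0]$ or $[0,T]$. By scale invariance near $o$ and smoothness elsewhere, we have
\begin{equation}\label{quad}
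\begin{gathered}
\|\cQ(v)-\cQ(v')\|_{0,N-2}\leq C\big(\|v\|_{2,N}+\|v'\|_{2,N}\big)\|v-v'\|_{2,N},\\
\|\cE\|_{0,N-2}\leq CT^{1-\alpha/2},
\end{gathered}
\end{equation}
for $v,v'$ of small norm, with $C$ independent of $T\leq T_0$.

\subsection{The linear theory}
We shall take $N$ large. For $t>0$ this dominates any instability of the expander. For $t<0$ it imposes only finitely many conditions on the initial data.

\begin{proposition}\label{PropLinModel}
There are $N\geq4$ and $C,R_1>0$ with the following property. For $I=[-1,0]$ and for $I=[0,1]$, there is a linear map $F\mapsto v$ such that
\[
\bar\cP v=F\ \text{ on }\R^3\times I,\qquad\|v\|_{2,N}\leq C\|F\|_{0,N-2}.
\]
In the first case $v(\cdot,-1)$ is supported in $B_{R_1}$, and in the second case $v(\cdot,0)=0$.
\end{proposition}
\begin{proof}
We may assume $\|F\|_{0,N-2}\leq1$.

{\em Step 1: barriers.} If $\bar\cP v=F$, then the Euclidean norm of $v$ satisfies
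\begin{equation}\label{Kato}
\mathcal K|v|^2\leq\bar\rho^2|F|^2,\qquad\mathcal K\coloneqq\partial_t-\bar g^{ij}\partial_i\partial_j-C_0\bar\rho^{-2},
\end{equation}
for a suitable $C_0$. Indeed, the first order term is absorbed by $-2\bar g^{ij}\langle\partial_iv,\partial_jv\rangle$. Consider $q=|x|^2+\Lambda(t-t_0)$, with $\Lambda\geq1$, on the set where
\begin{equation}\label{region}
q>0,\qquad|x|^2\leq2q,\qquad t-t_0\leq8\bar\rho^2.
\end{equation}
On this set $q\leq9\Lambda\bar\rho^2$, and $\bar g^{ij}\partial_i\partial_jq^N\leq C_1N^2q^{N-1}$ for $N\geq1$, where $C_1$ depends only on $\bar g$. Hence
\[
\mathcal Kq^N\geq\big((N-9C_0)\Lambda-C_1N^2\big)q^{N-1}.
\]
We fix $N_1=9C_0+4$, $N_2=N_1+1$ and $\Lambda=C_1N_2^2+1$. Then
\begin{equation}\label{barrier}
\mathcal Kq^N\geq q^{N-1}\quad\text{on the set \eqref{region}, for all }N\in[N_1,N_2].
\end{equation}

{\em Step 2: positive times.} Let $N\in(N_1,N_2)$ and $t_0=0$. For $t\geq0$ the conditions \eqref{region} hold, and $\bar\rho^2\leq q\leq\Lambda\bar\rho^2$. We solve $\bar\cP v_\delta=F$ on $\R^3\times[\delta,1]$ with zero data at $t=\delta$. By \eqref{Kato}, \eqref{barrier} and the maximum principle, $|v_\delta|^2\leq q^N$. The rescaled Schauder estimates give $\|v_\delta\|_{2,N}\leq C$. A subsequential limit as $\delta\to0$ is the required solution.

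If $v$ is the difference of two such solutions and $\eta>0$, then $|v|^2\leq\eta(q^{N_1}+q^{N_2})$ at $t=0$, near $(0,0)$ and near infinity. By the maximum principle this holds everywhere, so $v=0$. The solution is therefore unique, and it depends linearly on $F$.

{\em Step 3: the rescaled evolution for negative times.} Let $\cX$ be the Banach space of continuous tensors $v_0=o(|x|^{N_2})$ on $\R^3$, with norm $\sup(1+|x|^2)^{-N_2/2}|v_0|$. The space $C_c^\infty$ is dense in $\cX$. For $v_0\in\cX$, we solve $\bar\cP v=0$ with $v(\cdot,-1)=v_0$ and set
\[
(Av_0)(x)\coloneqq v\left(\tfrac x2,-\tfrac14\right).
\]
If $t_0=-2$, then \eqref{region} holds on $\R^3\times[-1,-\frac14]$, and there $q\geq1+|x|^2\geq\bar\rho^2$. The maximum principle gives
\begin{equation}\label{Abound}
|Av_0(x)|\leq\|v_0\|_\cX\left(\tfrac14|x|^2+2\Lambda\right)^{N_2/2}.
\end{equation}
The same argument with exponent $N_1$ shows that $A(C_c^\infty)\subset\cX$. So $A$ is a bounded operator on $\cX$. For each $R$, the operator $\chi_RA$ is compact by interior estimates, while \eqref{Abound} gives
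\[
\limsup_{R\to\infty}\|(1-\chi_R)A\|\leq2^{-N_2}.
\]
Thus the essential spectral radius of $A$ is at most $2^{-N_2}$. Outside the closed disc of this radius, the spectrum consists of isolated eigenvalues of finite algebraic multiplicity. We now fix $N\in(N_1,N_2)$ so that no point of the spectrum has modulus $2^{-N}$.

Let $\pi$ be the spectral projection associated with the eigenvalues of modulus greater than $2^{-N}$. It is real and has finite rank. For some $\theta\in(0,1)$ and all $j\geq0$,
\begin{equation}\label{dich}
\|A^j(1-\pi)\|\leq C\theta^j2^{-jN},\qquad\|A^{-j}\pi\|\leq C\theta^j2^{jN},
\end{equation}
where the inverse is taken on $\pi\cX$. By density, there is a finite-dimensional subspace $\mathcal Z\subset C_c^\infty$ that $\pi$ maps isomorphically onto $\pi\cX$. All its elements are supported in some ball $B_{R_1}$.

{\em Step 4: choice of the initial data.} Let $v$ solve $\bar\cP v=F$ on $\R^3\times[-1,0)$ with initial value $v_0\in\mathcal Z$, and put $v_j(x)=v(2^{-j}x,-4^{-j})$. The tensor $v(2^{-j}x,4^{-j}t)$ solves the same equation with a right-hand side bounded by $2^{-jN}\bar\rho^{N-2}$. Using the barrier with $t_0=-2$, we obtain
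\[
v_{j+1}=Av_j+F_j,\qquad|F_j(x)|\leq2^{-jN}\left(\tfrac14|x|^2+2\Lambda\right)^{N/2},
\]
where $F_j$ depends linearly on $F$ and not on $v_0$. In particular $F_j\in\cX$ and $\|F_j\|_\cX\leq C2^{-jN}$. We choose $v_0\in\mathcal Z$ so that $\pi v_0=-\sum_{i\geq0}A^{-i-1}\pi F_i$. Then
\[
v_j=A^j(1-\pi)v_0+\sum_{i<j}A^{j-i-1}(1-\pi)F_i-\sum_{i\geq j}A^{j-i-1}\pi F_i,
\]
and \eqref{dich} gives $\|v_j\|_\cX\leq C2^{-jN}$ for all $j\geq0$. The same barriers control the intermediate times, so
\[
|v|\leq C|t|^{N/2}\qquad\text{where }|x|^2\leq2\Lambda|t|.
\]

In the region $|x|^2\geq2\Lambda|t|$ we use the barrier with $t_0=0$. There \eqref{region} holds and $q$ is comparable to $\bar\rho^2$. We have just shown that $|v|^2\leq Cq^N$ on the lateral boundary, and this also holds at $t=-1$ because $v_0$ is bounded in $\mathcal Z$. The maximum principle, applied on each interval $[-1,-\delta]$, extends the bound to the whole region. Thus $|v|\leq C\bar\rho^N$ everywhere. The Schauder estimates now give $\|v\|_{2,N}\leq C$, and in particular $v$ extends to $t=0$ for $x\neq0$.
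\end{proof}

\begin{proposition}\label{PropLin}
Let $N$ be as above and let $T$ be small. On $M\times[-T,0]$ and on $M\times[0,T]$, the operator $\cP$ has linear right inverses $G^-$ and $G^+$ with $\|G^\pm F\|_{2,N}\leq C\|F\|_{0,N-2}$, where $C$ is independent of $T$. Moreover, $G^+F$ vanishes at $t=0$.
\end{proposition}
\begin{proof}
Let $I$ be either interval. Rescaling Proposition \ref{PropLinModel}, we get a right inverse $\bar G$ of $\bar\cP$ on $\R^3\times I$ with the same norm. The initial values of $\bar GF$ are supported in $B_{R_1\sqrt T}\subset B_1$. Let $\cP'$ be a parabolic operator on $M\times[-T_0,T_0]$, with smooth coefficients and scalar principal part, that agrees with $\cP$ outside $B_{1/4}$. Let $G'$ be its solution operator on $M\times I$ with zero initial data. The operator
\[
G_0F\coloneqq\chi_2\,\bar G(\chi_1F)+(1-\chi_{1/4})\,G'\big((1-\chi_1)F\big)
\]
is bounded independently of $T$, and
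\[
\cP G_0F-F=[\bar\cP,\chi_2]\,\bar G(\chi_1F)-[\cP',\chi_{1/4}]\,G'\big((1-\chi_1)F\big).
\]
The two commutators are first order spatial operators, supported in $\{2\leq|x|\leq4\}$ and $\{\frac14\leq|x|\leq\frac12\}$ respectively. On these sets, the tensors to which they are applied vanish at the initial time and have $C^{2,\alpha}$ norm at most $C\|F\|_{0,N-2}$. Therefore
\[
\|\cP G_0F-F\|_{0,N-2}\leq CT^{\alpha/2}\|F\|_{0,N-2}.
\]
For small $T$ we can take $G^\pm=G_0(\cP G_0)^{-1}$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{ThmGlue}]
By \eqref{quad} and Proposition \ref{PropLin}, for small $T$ the map $v\mapsto G^-(\cE+\cQ(v))$ is a contraction of a small ball for the norm $\|\cdot\|_{2,N}$. Its fixed point $v^-$ solves \eqref{PDE} on $M\times[-T,0]$, and $\|v^-\|_{2,N}\leq CT^{1-\alpha/2}$. We use the same $v^-$ for all $m$ models.

Let $v_0=v^-(\cdot,0)$, extended by zero at $o$, and regard it as a time-independent tensor on $M\times[0,T]$. Since $N\geq4$, it is of class $C^{2,\alpha}$ across $o$, and $\|v_0\|_{2,N}\leq C\|v^-\|_{2,N}$. For each model and small $T$, the map
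\[
v\longmapsto v_0+G^+\big(\cE-\cP v_0+\cQ(v)\big)
\]
is again a contraction of a small ball. Its fixed point $v^+$ solves \eqref{PDE} on $M\times[0,T]$, equals $v_0$ at $t=0$, and satisfies $\|v^+\|_{2,N}\leq CT^{1-\alpha/2}$.

The coefficients of \eqref{PDE} are smooth across $t=0$ away from $o$, so the time derivatives of $v^-$ and $v^+$ agree there. The two tensors thus combine to a $C^{2,\alpha}$ solution $v$ on $(M\times(-T,T))\smallsetminus\{(o,0)\}$. By interior regularity $v$ is smooth, and the rescaled estimates give $|\partial^j_xv|\leq C_j\rho^{N-j}$ near $(o,0)$ for every $j$.

We have obtained a solution of \eqref{GRFY} with $H=H_M+d(\hat b+\vartheta)$, so that $[H_t]=c$ for $t\neq0$. The metrics $g_t$ are uniformly equivalent to $g_M$. Near $(o,0)$ we have
\[
g=\bar g+O(\rho^N),\qquad H=\bar H+O(\rho^{N-1}),
\]
with the corresponding estimates for all spatial derivatives. Assertions ii) and iii) now follow from the homogeneity of the model and from the fact that $|\bar H|$ is comparable to $\bar\rho^{-1}$.
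\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{ThmSol}, we can choose conical shrinkers $(g_k,H_k)$ satisfying i), with $\sup|\Rm_{g_k}|$ strictly increasing, such that the cone of $(g_k,H_k)$ is also the cone of $k$ expanders with pairwise distinct values of $\sup|\Rm|$. Theorem \ref{ThmGlue} gives $k$ flows on $M$ through an isolated singularity. Their common restriction to $t<0$, pulled back by the flow of $-Y$, is the solution of \eqref{GRF} required in ii).

It remains to distinguish the continuations. Outside $B_{R\sqrt t}$ we have $t|\Rm|\leq C(R^{-2}+t)$. Together with Theorem \ref{ThmGlue} iii), this shows that along the $i$-th flow
\[
\lim_{t\to0^+}t\,\max_M|\Rm_{g_t}|
\]
equals the value of $\sup|\Rm|$ on the $i$-th expander. These $k$ numbers are distinct. Hence the $k$ continuations are pairwise non-isometric at every sufficiently small positive time.
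\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~B.~Angenent, D.~Knopf. Ricci solitons, conical singularities, and nonuniqueness. {\em Geom. Funct. Anal.} {\bf32} (2022), 411--489.

\bibitem{BK} R.~H.~Bamler, B.~Kleiner. Uniqueness and stability of Ricci flow through singularities. {\em Acta Math.} {\bf228} (2022), 1--215.

\bibitem{Bohm} C.~B\"ohm. Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces. {\em Invent. Math.} {\bf134} (1998), 145--176.

\bibitem{CFMP} C.~G.~Callan, D.~Friedan, E.~J.~Martinec, M.~J.~Perry. Strings in background fields. {\em Nuclear Phys. B} {\bf262} (1985), 593--609.

\bibitem{CCZ} H.-D.~Cao, B.-L.~Chen, X.-P.~Zhu. Recent developments on Hamilton's Ricci flow. {\em Surv. Differ. Geom.} {\bf12} (2008), 47--112.

\bibitem{CW} E.~Cochran, M.~Womack. Steady generalized Ricci solitons with SO(3) symmetries in dimension three. arXiv:2611.26899.

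\bibitem{FJ} B.~E.~Fridling, A.~Jevicki. Dual representations and ultraviolet divergences in nonlinear $\sigma$ models. {\em Phys. Lett. B} {\bf134} (1984), 70--74.

\bibitem{Fri} A.~Friedman. Partial Differential Equations of Parabolic Type. Prentice-Hall, 1964.

\bibitem{GFS} M.~Garcia-Fern\'andez, J.~Streets. Generalized Ricci Flow. {\em AMS University Lecture Series} {\bf76}, 2021.

\bibitem{GS} P.~Gianniotis, F.~Schulze. Ricci flow from spaces with isolated conical singularities. {\em Geom. Topol.} {\bf22} (2018), 3925--3977.

\bibitem{Ham} R.~S.~Hamilton. The formation of singularities in the Ricci flow. {\em Surv. Differ. Geom.} {\bf2} (1995), 7--136.

\bibitem{Ivey} T.~Ivey. Ricci solitons on compact three-manifolds. {\em Differential Geom. Appl.} {\bf3} (1993), 301--307.

\bibitem{KL} B.~Kleiner, J.~Lott. Singular Ricci flows I. {\em Acta Math.} {\bf219} (2017), 65--134.

\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov, N.~N.~Ural'ceva. Linear and Quasilinear Equations of Parabolic Type. {\em Transl. Math. Monogr.} {\bf23}, A.M.S., 1968.

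\bibitem{LY} X.~Li, Y.~Ye. On the shrinking solitons of generalized Ricci flow. arXiv:2404.06141.

\bibitem{Per} G.~Perelman. Ricci flow with surgery on three-manifolds. arXiv:math/0303109.

\bibitem{Pino} M.~Pino Carmona. Cylindrical generalized Ricci solitons in three dimensions. arXiv:2606.03983.

\bibitem{PR} F.~Podest\`a, A.~Raffero. Three-dimensional positively curved generalized Ricci solitons with SO(3)-symmetries. arXiv:2401.05028.

\bibitem{Sto} M.~Stolarski. Closed Ricci flows with singularities modeled on asymptotically conical shrinkers. arXiv:2202.03386.

\bibitem{Str} J.~Streets. Regularity and expanding entropy for connection Ricci flow. {\em J. Geom. Phys.} {\bf58} (2008), 900--912.

\bibitem{Str2} J.~Streets. Classification of solitons for pluriclosed flow on complex surfaces. {\em Math. Ann.} {\bf375} (2019), 1555--1595.

\end{thebibliography}
\end{document}
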